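\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Collapse dynamics for the Keller--Segel equation]{Determination of the collapse dynamics for the Keller--Segel equation in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how Dirac masses form at the blow-up time $T$ for the parabolic-elliptic Keller--Segel equation on $\R^n$, $n\geq3$. The data have arbitrary size and no symmetry, and the blow-up is only assumed to be at most polynomial. We prove that every Dirac mass is formed at the universal anomalous scale $(T-t)^{1/n}$. At this scale the solution approaches, continuously in time, a set of self-similar solutions of the inviscid equation. These profiles are compactly supported and do not charge sets of dimension less than $n-1$. They account for all the Newtonian energy to leading order, so that a Dirac mass forms if and only if this energy grows like $(T-t)^{-(n-2)/n}$, which is its maximal rate. The proof rests on a frequency formula for the Poisson field, in which the center is averaged against the solution itself.
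\end{abstract}

\maketitle

\section{Introduction}

\subsection{Chemotactic collapse in higher dimensions and main result}

This article concerns the Keller--Segel, or Smoluchowski--Poisson, system in dimension $n\geq 3$,
\begin{equation}\label{KS}
\begin{cases}
\partial_t u=\Delta u-\nabla\cdot(u\nabla\Phi_u), & (x,t)\in\R^n\times(0,T),\\
\Phi_u=\Gamma*u, & \Gamma(x)=\frac{|x|^{2-n}}{(n-2)\sigma},\quad \sigma=|\mathbb S^{n-1}|,\\
u(0)=u_0\geq0, & u_0\in L^1(\langle x\rangle^2dx)\cap L^\infty(\R^n).
\end{cases}
\end{equation}
It models chemotactic aggregation and, for $n=3$, a cloud of self-gravitating Brownian particles. The mass $M=\int u$ is conserved. We write
\[
E[u]=\int u\Phi_u=\int|\nabla\Phi_u|^2,\qquad I[u]=\int|x|^2u,\qquad \mathcal F[u]=\int u\ln u-\frac12E[u]
\]
for the Newtonian energy, the second moment and the free energy. They obey
\begin{equation}\label{identities}
\frac{d}{dt}I[u]=2nM-(n-2)E[u],\qquad \frac{d}{dt}\mathcal F[u]=-D(t),\quad D=\int u|\nabla\ln u-\nabla\Phi_u|^2 .
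\end{equation}
If the maximal time $T$ is finite, then $u(t)$ converges as $t\to T$ to a measure $u_T$ of mass $M$, see Lemma \ref{lem:trace}. An atom of $u_T$ is called a \emph{collapse}.

In the plane, collapse is carried by a concentrating stationary state. Buseghin and Collot \cite{BC} recently proved that all solutions with critical mass and finite second moment, radial or not, concentrate at one universal scale. Together with \cite{M} this completed the classification of radial dynamics \cite{BC2}, and it raises the question of which other anomalous laws hold for data in the large.

For $n\geq3$ there is no stationary state of finite mass, and several blow-up mechanisms coexist \cite{BCKSV}. They include self-similar solutions \cite{HMV2,GMS,GS}, anisotropic type I singularities \cite{CNNZ}, concentration along circles \cite{HNS,BDdPM}, and type II solutions in high dimensions \cite{HQSW}. Radially decreasing solutions do not collapse at the blow-up time \cite{SW}; see \cite{Fl} for Dirac masses appearing afterwards. The one known example of a collapse is the radial \emph{collapsing ring}. It was found by Herrero, Medina and Vel\'azquez \cite{HMV1}, and constructed rigorously, with its radial stability, by Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN}. There a mass $m$ lies near a sphere of radius $(nm/2\sigma)^{1/n}R(t)$, where
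\[
R(t)=(T-t)^{1/n}
\]
is much larger than the parabolic scale $\sqrt{T-t}$. That analysis uses well-prepared data and the scalar equation for the partial mass. We know of no earlier result on the scale or the shape of a non-radial collapse.

We show that \emph{the scale $R(t)$ and the self-similar character of the collapse are universal} among solutions that blow up at most polynomially, by which we mean that
\begin{equation}\label{P}
\sup_{0<t<T}(T-t)^{N}\|u(t)\|_{L^p}<\infty\quad\text{for some }N>0\text{ and some }p\in\Big(\frac{3n}{n+4},\infty\Big].\tag{P}
\end{equation}
The possible shapes are the following.

\begin{definition}\label{def:cc}
A \emph{central configuration} is a compactly supported measure $\mu\geq0$ with $E[\mu]<\infty$ such that, for every smooth vector field $X$,
\begin{equation}\label{cc}
\frac12\iint\nabla\Gamma(y-z)\cdot\big(X(y)-X(z)\big)\,d\mu(y)d\mu(z)+\frac1n\int y\cdot X\,d\mu=0 .
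\end{equation}
\end{definition}

This is the weak form of $\mu(\nabla\Phi_\mu+y/n)=0$. Let $\mu_{R,x_0}$ denote the image of $\mu$ under $y\mapsto x_0+Ry$. Then \eqref{cc} makes $\mu_{R(t),x_0}$ a solution of the inviscid equation $\partial_tu+\nabla\cdot(u\nabla\Phi_u)=0$.

\begin{theorem}[Universal collapse dynamics]\label{th:main}
Let $n\geq3$, and let $u$ be a solution of \eqref{KS} with finite maximal time $T$ that satisfies \eqref{P}. Let $m_i\delta_{x_i}$ be the atoms of $u_T$, and let $J_*\in\{0,1,\dots,\infty\}$ be their number. Then for each $i$ there exist $A_i,E_i>0$ such that the following hold.

\smallskip
\noindent\emph{(i) Scale.} For every $L>A_i$, every $a>0$ and $t$ close to $T$, with $C=C(u)$,
\[
\lim_{t\to T}\int_{|x-x_i|<LR(t)}u(x,t)\,dx=m_i,\qquad \sup_{x_0\in\R^n}\int_{|x-x_0|<aR(t)}u(x,t)\,dx\leq Ca^{\frac{n-2}2}.
\]

\noindent\emph{(ii) Profile.} The limit points as $t\to T$ of $R(t)^nu(x_i+R(t)\,\cdot\,,t)$, in the vague topology, form a compact connected set $\mathcal K_i$. All its elements are central configurations of mass $m_i$ and energy $E_i$, supported in $\{|y|\leq A_i\}$.

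\smallskip
\noindent\emph{(iii) Resolution in the energy space.} One has $\sum_iE_i<\infty$. There exist $\mu_i(t)\in\mathcal K_i$ such that, for every finite $J$ with $0\leq J\leq J_*$,
\begin{equation}\label{resolution}
u(t)=\sum_{i=1}^J\big(\mu_i(t)\big)_{R(t),x_i}+\tilde u_J(t),\qquad \lim_{t\to T}(T-t)^{\frac{n-2}n}\|\nabla\Phi_{\tilde u_J(t)}\|_{L^2}^2=\sum_{i>J}E_i .
\end{equation}
\end{theorem}

\begin{remark}
The exponent $N$ in \eqref{P} is arbitrary, and $p$ may be smaller than the critical exponent $n/2$. Nothing is assumed about the blow-up set, and the points $x_i$ need not be isolated in it. All the blow-up rates constructed in the works cited above are polynomial. We have not been able to remove \eqref{P}. Beyond a logarithmic bound on the entropy and the convergence of some integrals, it enters only in Step 2 of the proof of Proposition \ref{pr:small}.
\end{remark}

\subsection{Structure of the profiles and classification of the energy growth}

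The class of central configurations is large. It contains the uniform measure on the sphere of radius $(nm/2\sigma)^{1/n}$, which is the profile of the collapsing ring. It also contains unions of concentric spheres, and the \emph{uniform ball} $\mathbf 1_B$, where $B$ is the centered ball of volume $m$ (compare \cite{BLL}). A non-radial example for $n=3$ is the Maclaurin disc \cite{BT}, with density $\frac8{3\pi}(b^2-|y|^2)_+^{1/2}$ on a plane. The next result shows that no profile is thinner than these. In particular, the mass cannot fall in along filaments or as a cluster of point-like lumps.

\begin{theorem}[Structure of the profiles]\label{th:profiles}
In the setting of Theorem \ref{th:main}, let $\mu\in\mathcal K_i$.
\begin{enumerate}
\item For every $\kappa<n-1$, $\iint|y-z|^{-\kappa}d\mu d\mu<\infty$. Hence $\mu$ vanishes on every Borel set of Hausdorff dimension less than $n-1$.
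\item One has $I[\mu]=\frac{n(n-2)}2E_i$ and $c_nm_i^{1+2/n}\leq E_i\leq C_nm_i^{1+2/n}$, where $c_n,C_n>0$ depend only on $n$.
\item Either $\mathcal K_i$ consists of the uniform ball alone, or $(T-t)\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$.
\end{enumerate}
\end{theorem}

Taking $J=0$ in \eqref{resolution} and using \eqref{entropy} below, we obtain the following trichotomy.

\begin{corollary}[Classification of the energy growth]
For every solution of \eqref{KS} with $T<\infty$, exactly one of the following occurs.
\begin{enumerate}
\item \textbf{Blow-up without collapse.} Condition \eqref{P} holds, $u_T$ has no atom, and $E[u(t)]=o((T-t)^{-\frac{n-2}n})$.
\item \textbf{Self-similar collapse.} Condition \eqref{P} holds, $u_T$ has atoms, and
\[
E[u(t)]\sim-2\mathcal F[u(t)]\sim E_*(T-t)^{-\frac{n-2}n},\qquad c_n\sum_im_i^{1+\frac2n}\leq E_*\leq C_n\sum_im_i^{1+\frac2n}.
\]
\item \textbf{Superpolynomial blow-up.} $\limsup_{t\to T}(T-t)^N\|u(t)\|_{L^p}=\infty$ for all $N$ and all $p>\frac{3n}{n+4}$.
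\end{enumerate}
\end{corollary}

We do not know whether the third case occurs, whether $\mathcal K_i$ is always a single measure, or which central configurations other than the sphere are attained.

\subsection{Strategy, novelties, and organization of the article}

\subsubsection{A roadmap for the classification of collapses}
At the scale $R(t)$, equation \eqref{KS} becomes a gradient flow with a viscosity that tends to zero. The proof has four steps.

\smallskip
\noindent\textbf{Step 1.} \emph{No energy at small scales.} We show that pairs of points at distance less than $sR(t)$ carry a renormalized energy $O(s^\gamma)+o(1)$, on average in time. This bounds the energy and the dissipation, and thereby fixes the scale.

\smallskip
\noindent\textbf{Step 2.} \emph{Ejection of the outer mass.} An iteration in the spirit of De Giorgi \cite{DG} compares the mass in a distant shell with the mass that $u_T$ gives to a fixed shell. The renormalized mass and energy in an annulus are then integrable in time.

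\smallskip
\noindent\textbf{Step 3.} \emph{Self-similarity.} By Step 2, a localized self-similar free energy is monotone up to an integrable error. It plays the role of the weighted energy of Giga and Kohn \cite{GK}.

\smallskip
\noindent\textbf{Step 4.} \emph{Rigidity.} For the profiles, dimension reduction improves the exponent $\gamma$ to any number below $1$.

\subsubsection{Novelties and difficulties}

\emph{(i) Vanishing viscosity for the Newtonian kernel.} In the plane, the symmetrized nonlinearity has a bounded kernel and is controlled by the mass \cite{SS}, and even there inviscid limits involve defect measures \cite{Po}. For $n\geq3$ this kernel is as singular as $\Gamma$. Neither a bound on the renormalized energy nor its compactness follows from \eqref{identities}.

\smallskip
\emph{(ii) An averaged frequency formula.} Almgren's frequency \cite{Al,GL} applies to functions $v$ that are stationary under inner variations, provided $v\Delta v=0$; see for instance \cite{CL}. A Poisson field is not constant on the support of its density, so this condition fails. We consider $v(x)-v(\cdot)$ and average over the center $x$ against the density. The offending term is then antisymmetric and cancels. The same average turns the force in the Pohozaev identity into a time derivative. We have not found this form of the frequency formula in the literature.

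\smallskip
\emph{(iii) Convergence for all times.} There is no explicit profile to linearize around, and the background mass may leave the collapse zone with no decay rate. This is why Step 2 must give integrability and not only smallness.

\smallskip
Our terminology comes from total collisions in the $N$-body problem \cite{Wi}. Planar analogues of \eqref{cc} describe the limiting vorticities of Ginzburg--Landau theory \cite{SaSe,Ro}.

\subsubsection{Organization of the article}
Sections \ref{sec:notation} and \ref{sec:lwp} contain notation and standard facts. Step 1 occupies Sections \ref{sec:freq} and \ref{sec:scale}, and Step 2 is Section \ref{sec:ejection}. Theorem \ref{th:main} is proved in Section \ref{sec:selfsimilar}, and Theorem \ref{th:profiles} in Section \ref{sec:profiles}.

\section{Notation}\label{sec:notation}

\subsection*{Analysis on $\R^n$}
The ball $B_s(x)$ is open, $B_s=B_s(0)$, and $d\omega$ is the uniform probability measure on $\mathbb S^{n-1}$. We write $\Gamma(s)$ for the value of $\Gamma$ on $\partial B_s$. A density is identified with the associated measure. Vague convergence is convergence against $C_c(\R^n)$; it makes the nonnegative measures of mass at most $M$ a compact metrizable space. For functions of the radius $s$, a prime means
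\[
f'=s\,\partial_sf .
\]

\subsection*{Potentials}
For a finite measure $\rho\geq0$ with $v=\Phi_\rho$ we set $w_s(x,\omega)=v(x)-v(x+s\omega)$ and
\[
\theta_s(x)=\frac{\rho(B_s(x))}{\sigma s^{n-2}},\qquad Z_s(x)=\int(\Gamma(x-y)-\Gamma(s))_+\,d\rho(y),\qquad G_s(x)=\int\frac{d\rho(y)}{(s+|x-y|)^{n-1}} .
\]
By Newton's theorem and Fubini's theorem, $Z_s=\int w_s\,d\omega=\int_0^s\theta_\varsigma\,d\varsigma/\varsigma$. Moreover
\begin{equation}\label{elementary}
\theta_{s/2}\lesssim Z_s,\qquad\theta_{2s}\lesssim sG_s,\qquad\int_{B_s(x)}\Gamma(x-y)\,d\rho(y)=Z_s(x)+\frac{\theta_s(x)}{n-2},\qquad|\nabla(v-Z_s)|\lesssim G_s .
\end{equation}
For a smooth density, symmetrization and integration by parts give
\begin{equation}\label{sym}
\int\rho\nabla v\cdot X=\frac12\iint\nabla\Gamma(y-z)\cdot(X(y)-X(z))\,d\rho\,d\rho=\int\Big(\nabla X(\nabla v,\nabla v)-\frac12|\nabla v|^2\,\nabla\cdot X\Big).
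\end{equation}
The kernel in the middle is $O(\|\nabla X\|_{L^\infty}\Gamma(y-z))$. By mollification, the second equality holds for every measure of finite energy.

\subsection*{Inequalities}
Constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $n$ and on the solution $u$. In \eqref{elementary} and in Lemma \ref{lem:static} they depend only on $n$.

\section{Local well-posedness and renormalization}\label{sec:lwp}

We use the classical local theory, see \cite{Bi}. For $u_0\not\equiv0$, problem \eqref{KS} has a unique maximal solution. It is smooth and positive on $\R^n\times(0,T)$, belongs to $C([0,T),L^1(\langle x\rangle^2dx))$ and to $C((0,T),W^{k,1}\cap W^{k,\infty})$ for all $k$, and satisfies \eqref{identities}.

\begin{lemma}\label{lem:trace}
If $T<\infty$, then $u(t)$ converges against bounded continuous functions to a measure $u_T$. If \eqref{P} holds, then
\begin{equation}\label{entropy}
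-C\leq\int u\ln u\leq C(1+|\ln(T-t)|).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{identities}, $I[u]$ is bounded and $E[u]\in L^1(0,T)$. So $\frac d{dt}\int u\varphi\in L^1(0,T)$ for $\varphi\in C_c^\infty$ by \eqref{sym}, and the family $u(t)$ is tight. The lower bound in \eqref{entropy} follows from the bound on $I[u]$. The upper bound is Jensen's inequality $\int u\ln u\leq\frac M{p-1}\ln(M^{-1}\int u^p)$, where we may take $p<\infty$ by interpolation.
\end{proof}

From now on $u$ is as in Theorem \ref{th:main}. Given $x_0\in\R^n$, we set
\[
y=\frac{x-x_0}{R(t)},\quad\tau=-\ln(T-t),\quad\rho(y,\tau)=R(t)^nu(x,t),\quad v=\Phi_\rho,\quad\alpha=\frac{n-2}n,\quad\eps(\tau)=e^{-\alpha\tau}.
\]
Then $E[\rho(\tau)]=\eps(\tau)E[u(t)]$ and
\begin{equation}\label{ssKS}
\partial_\tau\rho+\nabla\cdot(\rho U)=0,\qquad U=\nabla v+\frac yn-\eps\nabla\ln\rho .
\end{equation}
We write $\mathcal D=\partial_\tau+\frac yn\cdot\nabla$. Interpolating with the mass and increasing $N$, we may assume that for large $\tau$
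\begin{equation}\label{P2}
\|\rho(\tau)\|_{L^p}\leq e^{N\tau},\qquad\text{where}\quad q:=\frac{2p}{3(p-1)}\in\Big(\frac n{n-1},\frac n{n-2}\Big).
\end{equation}
Indeed, $q$ increases to $n/(n-2)$ as $p$ decreases to $3n/(n+4)$.

\section{The averaged frequency formula}\label{sec:freq}

This section proves the following estimate, on which the rest of the article depends.

\begin{proposition}[No energy at small scales]\label{pr:small}
There exist $\gamma\in(0,\frac1{20}]$ and $\tau_0$ with the following property. Let $\tau_1\geq\tau_0$ and $0<r\leq1$. Let $g\geq0$ be smooth on $\R^n\times[\tau_1,\infty)$ with
\begin{equation}\label{admissible}
|\nabla g|+r|\nabla^2g|+|\mathcal Dg|\leq1,\qquad\text{and set}\quad\chi=\exp\big(-(3N+1)(\tau-\tau_1)-g/r\big).
\end{equation}
Then for $0<s\leq r$, with a constant independent of $\tau_1,r,g,s$,
\begin{equation}\label{small}
\int_{\tau_1}^\infty\!\!\int\chi\rho Z_s^2\,dyd\tau\lesssim\Big(\frac sr\Big)^{2\gamma}r^2\int_{\tau_1}^\infty\!\!\int\chi\rho(1+G_r^2)\,dyd\tau+\eps(\tau_1)^{1/2}.
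\end{equation}
\end{proposition}

\subsection{Estimates at fixed time}

Let $\rho\geq0$ be a finite measure with $v=\Phi_\rho\in L^2(\rho)$. Let $\chi>0$ be bounded with $|\nabla\chi|\leq\chi/r$. We denote by $\|\cdot\|$ the norm of $L^2(\chi(x)d\rho(x)d\omega)$, and define
\begin{equation}\label{hae}
h(s)=\|w_s\|,\qquad a(s)=\|w_s'\|,\qquad e(s)=\frac1{\sigma s^{n-2}}\int\chi(x)\int_{B_s(x)}|\nabla v|^2\,dy\,d\rho(x).
\end{equation}
Since $\nabla v\in L^2(\R^n)$, the functions $h^2$ and $e$ are locally absolutely continuous on $(0,\infty)$. Relations involving derivatives in $s$ are meant almost everywhere.

\begin{lemma}\label{lem:static}
For $0<s\leq r$,
\begin{align}
&\|\theta_s\|\lesssim\|Z_s\|\leq h,\qquad h^2\lesssim\|Z_s\|^2+e,\label{st1}\\
&\big|e-\tfrac12(h^2)'\big|\lesssim\tfrac sr(h^2+e),\label{st2}\\
&e\lesssim\|sG_s\|\,\|Z_s\|+\|sG_s\|^2.\label{st3}
\end{align}
If $\chi\equiv1$, these hold for all $s>0$, and $e=\frac12(h^2)'$.
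\end{lemma}

\begin{proof}
We use throughout that $\chi(x)\approx\chi(y)$ when $|x-y|\lesssim s$.

\smallskip
\noindent\textbf{Step 1.} \emph{Proof of \eqref{st1}.} Partition $\R^n$ into cubes $Q$ of diameter $s/4$, and let $\chi_Q=\sup_Q\chi$. For $x\in Q$ we have $Q\subset B_{s/2}(x)$, while $B_s(x)$ is covered by a bounded number of cubes near $Q$. By H\"older's inequality,
\[
\int\chi\,\rho(B_s(x))^2d\rho\lesssim\sum_Q\chi_Q\,\rho(Q)^3\lesssim\int\chi\,\rho(B_{s/2}(x))^2d\rho .
\]
So $\|\theta_s\|\lesssim\|\theta_{s/2}\|\lesssim\|Z_s\|$. As $Z_s=\int w_sd\omega$, the other two bounds are Jensen's inequality and the trace Poincar\'e inequality on $B_s(x)$.

\smallskip
\noindent\textbf{Step 2.} \emph{Proof of \eqref{st2}.} Green's formula reads
\[
\int_{B_s(x)}|\nabla v|^2=\int_{B_s(x)}(v(y)-v(x))\,d\rho(y)+\sigma s^{n-2}\int w_sw_s'\,d\omega .
\]
We integrate against $\chi\,d\rho$ and exchange $x$ and $y$, which gives
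\[
e-\frac12(h^2)'=\frac1{2\sigma s^{n-2}}\iint_{|x-y|<s}(\chi(x)-\chi(y))(v(y)-v(x))\,d\rho(x)d\rho(y).
\]
This vanishes if $\chi$ is constant. In general, let $V(x)$ be the Lebesgue average of $|v-v(x)|$ on $B_s(x)$. If $|x-y|<s$, averaging over $B_s(x)\cap B_s(y)$ shows that $|v(x)-v(y)|\lesssim V(x)+V(y)$. Friedrichs' inequality $\int_{B_s}f^2\lesssim s\int_{\partial B_s}f^2+s^2\int_{B_s}|\nabla f|^2$ gives $\|V\|^2\lesssim h^2+e$. The right-hand side above is therefore $O(\frac sr\|\theta_s\|\|V\|)=O(\frac sr(h^2+e))$.

\smallskip
\noindent\textbf{Step 3.} \emph{Proof of \eqref{st3}.} Write $v=v_1+v_2$, where $v_1$ is the potential of $\mathbf 1_{B_{2s}(x)}\rho$. Then $|\nabla v_2|\lesssim G_s(x)$ on $B_s(x)$, and
\[
\int_{\R^n}|\nabla v_1|^2\leq\int_{B_{2s}(x)}Z_s\,d\rho+\Gamma(s)\rho(B_{2s}(x))^2 .
\]
By Fubini's theorem, $e\lesssim\|\theta_{2s}\|\|Z_s\|+\|\theta_{2s}\|^2+\|sG_s\|^2$. We conclude by \eqref{elementary}.
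\end{proof}

\subsection{The averaged Pohozaev identity}

We now take $\rho$ and $\chi$ as in Proposition \ref{pr:small}. Until the end of this section, $\|\cdot\|^2$, $h^2$, $a^2$ and $e$ include an integration over $\tau\in(\tau_1,\infty)$. These integrals converge (for $a^2$, at almost every $s$), because $E[\rho]\lesssim e^{2N\tau}$ by the Hardy--Littlewood--Sobolev inequality, and because of \eqref{bottom} below. Lemma \ref{lem:static} remains valid by the Cauchy--Schwarz inequality. We set
\[
\eps_1=\eps(\tau_1),\qquad\mathfrak m=\int_{\tau_1}^\infty\!\!\int\chi\rho\leq M .
\]

\begin{lemma}\label{lem:poho}
For $0<s\leq r$,
\[
e'\geq\Big(2-C\frac sr\Big)a^2-C\frac sr\,e-C\Big(\frac{s^2}r+\eps_1\Big)\sqrt{\mathfrak m}\,h .
\]
\end{lemma}

\begin{proof}
By \eqref{admissible}, $r|\nabla\chi|+r^2|\nabla^2\chi|+r|\mathcal D\chi|\lesssim\chi$. Consider the symmetric function
\[
\psi(x,y,\tau)=\tfrac12\bar\chi\,(s^2-|x-y|^2)_+,\qquad\bar\chi=\tfrac12\big(\chi(x,\tau)+\chi(y,\tau)\big).
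\]
For fixed $x$ and $\tau$, let $B=B_s(x)$, with outer normal $\nu$, and let $X=-\nabla_y\psi$ on $B$. Then
\[
X=s\bar\chi\nu\ \text{ on }\partial B,\qquad\bar\chi=\chi(x)\big(1+O(\tfrac sr)\big),\qquad\nabla X=\chi(x)\big(\mathrm{Id}+O(\tfrac sr)\big).
\]
We estimate in two ways the quantity
\[
\mathcal J=\frac2{\sigma s^{n-2}}\int_{\tau_1}^\infty\!\!\int\rho(x)\int_B\rho\nabla v\cdot X\,dy\,dx\,d\tau .
\]

\noindent\textbf{Step 1.} \emph{Using the Poisson equation.} Since $\rho=-\Delta v$, integration by parts gives
\[
\int_B\rho\nabla v\cdot X=s\int_{\partial B}\bar\chi\Big(\frac12|\nabla v|^2-(\partial_\nu v)^2\Big)+\int_B\Big(\nabla X(\nabla v,\nabla v)-\frac12|\nabla v|^2\,\nabla\cdot X\Big).
\]
After integration against $\sigma^{-1}s^{2-n}\chi\rho\,dxd\tau$, the terms $s\int_{\partial B}|\nabla v|^2$, $s\int_{\partial B}(\partial_\nu v)^2$ and $\int_B|\nabla v|^2$ become $e'+(n-2)e$, $a^2$ and $e$ respectively. Hence
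\begin{equation}\label{J1}
\mathcal J\leq e'-2a^2+C\frac sr\big(e'+(n-1)e\big).
\end{equation}

\noindent\textbf{Step 2.} \emph{Using the evolution equation.} Let $Q(\tau)=\iint\psi\,\rho(x)\rho(y)$. By \eqref{ssKS} and the symmetry of $\psi$,
\[
2\int\rho(x)\int_B\rho\nabla v\cdot X=-\frac{dQ}{d\tau}+\iint\Big(\partial_\tau+\frac{x\cdot\nabla_x+y\cdot\nabla_y}n\Big)\psi\;\rho(x)\rho(y)+2\eps\int\rho(x)\int_B\nabla\rho\cdot X .
\]
As $Q(\tau)\to0$, the first term on the right integrates to $Q(\tau_1)\geq0$. The kernel in the second term is $O(\frac{s^2}r\chi(x)\mathbf 1_{|x-y|<s})$. For the third term,
\[
\int_B\nabla\rho\cdot X=s\int_{\partial B}\bar\chi\rho-\int_B\rho\,\nabla\cdot X\geq-C\chi(x)\rho(B).
\]
Using \eqref{st1}, we obtain
\[
\mathcal J\geq-C\Big(\frac{s^2}r+\eps_1\Big)\int_{\tau_1}^\infty\!\!\int\chi\rho\,\theta_s\geq-C\Big(\frac{s^2}r+\eps_1\Big)\sqrt{\mathfrak m}\,h .
\]
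We combine this with \eqref{J1} and divide by $1+Cs/r$.
\end{proof}

\subsection{Almost monotonicity of the frequency}

\begin{proof}[Proof of Proposition \ref{pr:small}]
We regularize the height $h^2$ and introduce two versions of the frequency:
\[
Y=h^2+s^2\mathfrak m+\eps_1,\qquad\mathcal N=\frac{e+s^2\mathfrak m}Y\geq0,\qquad\mathcal P=\frac{Y'}{2Y},\qquad\delta=\frac sr+\eps_1^{1/2}.
\]
We work in the range $s\leq cr$. The small constant $c$ and the large constant $\tau_0$ are fixed below; they make $\delta$ small.

\smallskip
\noindent\textbf{Step 1.} \emph{Differential inequality.} By \eqref{st2},
\begin{equation}\label{NP}
|\mathcal N-\mathcal P|\leq C_1\delta(1+\mathcal N).
\end{equation}
The Cauchy--Schwarz inequality gives $\mathcal P^2Y\leq a^2+s^2\mathfrak m$. The last term in Lemma \ref{lem:poho} is $O(\delta Y)$. Therefore
\[
\mathcal N'=\frac{e'+2s^2\mathfrak m}Y-2\mathcal N\mathcal P\geq(2-C\delta)\mathcal P^2-2\mathcal N\mathcal P-C\delta(1+\mathcal N)\geq-C_2\delta(1+\mathcal N)^2,
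\]
where we used \eqref{NP} in the last inequality. In other words,
\begin{equation}\label{monotone}
\Big(\frac{\mathcal N}{1+\mathcal N}\Big)'\geq-C_2\delta .
\end{equation}

\noindent\textbf{Step 2.} \emph{The smallest scale.} For $q$ as in \eqref{P2}, $\|\Gamma-\Gamma(\cdot+s\omega)\|_{L^q}=Cs^b$ with $b=2-n+n/q>0$. By the inequalities of H\"older and Young, $\int\rho\,w_s^2\,dx\lesssim s^{2b}\|\rho\|_{L^p}^3$ for every $\omega$. Hence
\begin{equation}\label{bottom}
h(s)^2\lesssim s^{2b}e^{3N\tau_1}.
\end{equation}
So there is $K\geq1$, depending only on $n,p,N$, such that
\[
Y(s_0)\lesssim\eps_1\qquad\text{for}\quad s_0=\eps_1^K .
\]
We set $\gamma=1/(20K)$. Note that $\int_{s_0}^{cr}\delta\,ds/s\leq c+K\eps_1^{1/2}|\ln\eps_1|$ if $s_0<cr$. We fix $c$ and $\tau_0$ so that $C_2$ times this bound is at most $\gamma$, and so that $C_1\delta\leq\gamma/2$ for $s\leq cr$.

\smallskip
\noindent\textbf{Step 3.} \emph{Conclusion.} Let $\mathcal B^2=r^2\mathfrak m+\|rG_r\|^2$. Assume $s_0<cr$. We claim that
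\begin{equation}\label{claimY}
Y(s)\lesssim(s/r)^{2\gamma}\mathcal B^2+\eps_1^{1/2}\qquad\text{for }s_0\leq s\leq cr .
\end{equation}
Suppose first that $\mathcal N\leq4\gamma$ on $[s_0,s]$. Then $\mathcal P\leq5\gamma$ there by \eqref{NP}, so $Y(s)\leq s_0^{-10\gamma}Y(s_0)\lesssim\eps_1^{1/2}$.

Otherwise, \eqref{monotone} gives $\frac{\mathcal N}{1+\mathcal N}\geq\frac{4\gamma}{1+4\gamma}-\gamma\geq2\gamma$ on $[s,cr]$. Then $\mathcal P\geq\gamma$ there by \eqref{NP}, so $Y(s)\leq(s/cr)^{2\gamma}Y(cr)$. At the radius $cr$, \eqref{st3} yields
\[
2\gamma Y\leq e+(cr)^2\mathfrak m\lesssim\mathcal B\sqrt Y+\mathcal B^2 .
\]
Thus $Y(cr)\lesssim\mathcal B^2$, and \eqref{claimY} follows.

Now $\|Z_s\|^2\leq Y(s)$, and $Z_s$ is nondecreasing in $s$. So \eqref{claimY} and the bound on $Y(s_0)$ prove \eqref{small} for all $s\leq cr$, whether or not $s_0<cr$. For $cr\leq s\leq r$ we use $Z_s\leq Z_{cr}+CrG_r$.
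\end{proof}

\section{The scale of the collapse}\label{sec:scale}

\begin{proposition}\label{pr:scale}
For $\tau$ large, $0<s\leq1$ and $0<\ell\leq1$,
\begin{equation}\label{nodefect}
\int_\tau^{\tau+1}\!\!\int\rho Z_s\lesssim s^\gamma+\eps(\tau)^{1/4},
\end{equation}
\begin{equation}\label{energybound}
E[\rho(\tau)]\leq\frac{e^{\alpha\ell}}\ell\int_\tau^{\tau+\ell}E[\rho]+C\tau\eps(\tau),\qquad\text{and}\qquad E[\rho(\tau)]\lesssim1 .
\end{equation}
If $u_T(\{x_0\})=m$, then for all $L>0$,
\begin{equation}\label{tight}
\int_{B_L}\rho(\tau)\geq m-\frac CL,\qquad\text{and}\qquad\lim_{\bar r\to0}\limsup_{\tau\to\infty}\int_{|y|\leq\bar re^{\tau/n}}\rho(\tau)=m .
\end{equation}
\end{proposition}

\begin{proof}
Proposition \ref{pr:small} with $g=0$ and $r=1$ gives \eqref{nodefect}, since $G_1\leq M$. As $v\leq Z_1+\Gamma(1)M$, we get $\int_\tau^{\tau+1}E[\rho]\lesssim1$. The decrease of $\mathcal F$ and \eqref{entropy} show that $E[u(t)]\leq E[u(\tilde t)]+C\tau$ for all $\tilde t\geq t$. Averaging over $\tilde t$ proves \eqref{energybound}.

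Next let $t_j=T-2^{-j}(T-t)$. By \eqref{identities}, \eqref{entropy} and \eqref{energybound}, $\int_{t_j}^{t_{j+1}}D\lesssim(T-t_j)^{-\alpha}$. Since $1-\alpha=2/n$,
\[
\int_t^T\sqrt D\lesssim\sum_{j\geq0}(T-t_j)^{\frac{1-\alpha}2}\lesssim R(t).
\]
For a bounded Lipschitz function $\varphi\not\equiv0$, the Cauchy--Schwarz inequality gives $|\frac d{dt}(\int\varphi^2u)^{1/2}|\leq\|\nabla\varphi\|_{L^\infty}\sqrt D$. We fix $t$, take $\varphi=(1-\frac{|x-x_0|}{LR(t)})_+$, and integrate from $t$ to $T$. This yields $(\int_{B_L}\rho)^{1/2}\geq\sqrt m-C/L$, which implies the first part of \eqref{tight}. The second part follows from Lemma \ref{lem:trace}.
\end{proof}

\section{Ejection of the outer mass}\label{sec:ejection}

In this section and the next, $x_0$ is an atom of $u_T$ of mass $m$.

\begin{proposition}\label{pr:ejection}
There exists $A>0$ such that $\int_{B_L}\rho(\tau)\to m$ for every $L\geq2A$. Moreover, setting
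\[
\mathcal A=\{3A\leq|y|\leq7A\},\qquad\mathcal T(\tau)=\int_{|y|\geq2A}\frac{\rho(y,\tau)}{|y|^{n-1}}\,dy,
\]
we have for some $\tau_*$,
\begin{equation}\label{integrable}
\int_{\tau_*}^\infty\Big(\int_{\mathcal A}\rho(1+v^2)\,dy+\mathcal T(\tau)\Big)d\tau<\infty .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{Nested shells.} Let $r_*\in(0,1)$ be small, to be fixed below. By \eqref{tight} there are $A\geq n+2$, $\bar r>0$ and $\tau_*\geq\tau_0$ such that $MA^{1-n}\leq r_*$, $\bar re^{\tau_*/n}\geq8A$, and
\begin{equation}\label{outersmall}
\int_{A/2\leq|y|\leq2\bar re^{\tau/n}}\rho(\tau)\leq r_*^n\qquad\text{for all }\tau\geq\tau_* .
\end{equation}
Fix a real number $k\geq\tau_*$. For $\tau\geq k$ and $0\leq\ell\leq1$ we define
\[
\lambda=e^{(\tau-k)/n},\qquad\xi_\pm=\frac{|y|\pm n}\lambda,\qquad\Omega_\ell(\tau)=\{y:\ \xi_->A+\ell,\ \ \xi_+<8A-\ell\}.
\]
Note that $\{2A\lambda\leq|y|\leq7A\lambda\}\subset\Omega_1\subset\Omega_0\subset\{A<|y|<\bar re^{\tau/n}\}$. We will prove that
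\begin{equation}\label{shell}
\sup_{\tau\geq k}\int_{\Omega_1}\rho+\int_k^{k+1}\!\!\int_{\Omega_1}\rho v^2\lesssim\Theta(k):=u_T(S_k)+\eps(k)^{1/4},
\end{equation}
where $S_k=\{A\leq e^{k/n}|x-x_0|\leq8A\}$. For $i\geq0$ let
\[
\ell_i=1-2^{-i},\qquad r_i=4^{-i}r_*,\qquad f_i=\sup_{\tau\geq k}\int_{\Omega_{\ell_i}(\tau)}\rho(\tau).
\]
We have $f_0\leq r_0^n$ by \eqref{outersmall}, and $\inf_if_i>0$ since $\rho>0$. So there is $j\geq0$ with
\begin{equation}\label{stopping}
f_i\leq r_i^n\quad\text{for }i\leq j,\qquad f_{j+1}>r_{j+1}^n .
\end{equation}
Put $\hat\ell=\ell_j+2^{-j}/6$ and $\check\ell=\ell_j+2^{-j}/3$. The four numbers $\ell_j<\hat\ell<\check\ell<\ell_{j+1}$ are equally spaced. In Steps 1--3, constants do not depend on $r_*,A,k,j$.

For two consecutive ones $\ell<\tilde\ell$, we use a cut-off $\varphi=\varphi_-(\xi_-)\varphi_+(\xi_+)$ with values in $[0,1]$, equal to $1$ on $\Omega_{\tilde\ell}$ and to $0$ outside $\Omega_\ell$. We take $\varphi_-$ nondecreasing and $\varphi_+$ nonincreasing. Since $\mathcal D\xi_\pm=\mp\lambda^{-1}$ and $|\nabla\xi_\pm|=\lambda^{-1}$,
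\begin{equation}\label{cutoff}
|\nabla\varphi|\leq\mathcal D\varphi\lesssim2^j\lambda^{-1},\qquad|\nabla^2\varphi|\lesssim4^j\lambda^{-2}.
\end{equation}

\noindent\textbf{Step 2.} \emph{The field in the shell.} Let $y\in\Omega_{\hat\ell}$. For $i\leq j$, the ball of center $y$ and radius $2^{-i}/6$ lies in $\Omega_{\ell_i}$. The mass not counted in \eqref{outersmall} is at distance at least $A/2$ from $y$. Hence, by \eqref{stopping},
\begin{equation}\label{farfield}
G_{r_j}(y)\lesssim r_j^{1-n}f_j+\sum_{i<j}2^{i(n-1)}f_i+r_*^n+MA^{1-n}\lesssim r_* .
\end{equation}
For $r_*$ small, \eqref{elementary} then shows that on $\Omega_{\hat\ell}$,
\begin{equation}\label{farfield2}
|\nabla(v-Z_{r_j})|\leq1,\qquad\theta_{r_j}\lesssim r_j,\qquad0\leq v-Z_{r_j}\lesssim G_{r_j}+M\lesssim1 .
\end{equation}

Let $\hat\varphi$ be the cut-off associated with $(\hat\ell,\check\ell)$. For a small constant $c$, the function $g=c2^{-j}(1-\hat\varphi)$ satisfies \eqref{admissible} with $r=r_j$. It vanishes on $\Omega_{\check\ell}$. Outside $\Omega_{\hat\ell}$ we have $e^{-g/r_j}\leq\exp(-cr_j^{-1/2})\lesssim r_j^{3n}$ and $G_{r_j}\leq Mr_j^{1-n}$. With \eqref{stopping} and \eqref{farfield}, this gives $\iint\chi\rho(1+G_{r_j}^2)\lesssim r_j^n$. By Proposition \ref{pr:small}, for every $\tau_1\geq k$,
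\begin{equation}\label{nearfield}
\int_{\tau_1}^{\tau_1+1}\!\!\int_{\Omega_{\check\ell}}\rho Z_{r_j}^2\lesssim r_j^{n+2}+\eps(k)^{1/2}.
\end{equation}

\noindent\textbf{Step 3.} \emph{Comparison with the final measure.} Let $\varphi$ be the cut-off associated with $(\check\ell,\ell_{j+1})$. By \eqref{ssKS},
\[
\frac d{d\tau}\int\rho\varphi=\int\rho\big(\mathcal D\varphi+\nabla\varphi\cdot\nabla(v-Z_{r_j})\big)+\eps\int\rho\Delta\varphi+\int\rho\nabla\varphi\cdot\nabla Z_{r_j}.
\]
The first term is nonnegative by \eqref{cutoff} and \eqref{farfield2}. The last one equals
\[
\frac12\iint_{|y-z|<r_j}\nabla\Gamma(y-z)\cdot(\nabla\varphi(y)-\nabla\varphi(z))\,\rho(y)\rho(z),
\]
and the integrand vanishes unless $y$ or $z$ belongs to $\Omega_{\check\ell}$. By \eqref{elementary}, \eqref{cutoff} and \eqref{farfield2},
\[
\frac d{d\tau}\int\rho\varphi\geq-C4^j\lambda^{-2}\int_{\Omega_{\check\ell}}\rho\,(Z_{r_j}+r_j+\eps).
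\]
In the variable $x$, the function $\varphi$ converges uniformly as $\tau\to\infty$ to a function supported in $S_k$. So $\lim\int\rho\varphi\leq u_T(S_k)$. We integrate from any $\tau\geq k$ to $\infty$, using \eqref{stopping}, \eqref{nearfield} and the Cauchy--Schwarz inequality on each unit interval. Since $4^jr_j=r_*$, this gives
\[
f_{j+1}\leq u_T(S_k)+C4^j\big(r_j^{n+1}+r_j^{n/2}\eps(k)^{1/4}\big)\leq C\Theta(k)+Cr_*r_{j+1}^n .
\]
We fix $r_*$ so that $Cr_*\leq1/2$. By \eqref{stopping}, we obtain $r_{j+1}^n<f_{j+1}\lesssim\Theta(k)$. Together with \eqref{farfield2} and \eqref{nearfield}, this proves \eqref{shell}.

\smallskip
\noindent\textbf{Step 4.} \emph{Summation.} Each point $x$ belongs to $S_k$ only for $k$ in an interval of length $n\ln8$. Hence $\Theta$ tends to $0$, is integrable, and is summable over the integers.

For $k\leq\tau\leq k+1$ we have $2\lambda\leq3$, so $\mathcal A\subset\Omega_1(\tau)$. Summing \eqref{shell} over $k$ bounds the first term in \eqref{integrable}. Next, \eqref{shell} with $k=\tau-in\ln2$ gives, as long as $k\geq\tau_*$,
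\[
\int_{2A\leq2^{-i}|y|\leq7A}\rho(\tau)\lesssim\Theta(\tau-in\ln2).
\]
The part of $\{|y|\geq2A\}$ not covered by these annuli contributes $O(e^{-(n-1)(\tau-\tau_*)/n})$ to $\mathcal T$. So $\mathcal T$ is integrable. The same bound shows that $\int_{2A\leq|y|\leq L}\rho(\tau)\to0$ for every $L$. The first assertion then follows from \eqref{tight}.
\end{proof}

\section{Asymptotic self-similarity}\label{sec:selfsimilar}

\subsection{A localized free energy}

Let $\zeta$ be a smooth cut-off with values in $[0,1]$, equal to $1$ on $B_{4A}$ and to $0$ outside $B_{5A}$. We localize the interaction with the weight $W(y,z)=\min(\zeta(y),\zeta(z))^2$, and set
\[
\mathcal G(\tau)=\eps\int\zeta^2\rho\ln\rho-\frac12\iint W(y,z)\Gamma(y-z)\rho(y)\rho(z)-\frac1{2n}\int\zeta^2|y|^2\rho .
\]

\begin{lemma}\label{lem:lyapunov}
As $\tau\to\infty$, the first term of $\mathcal G$ tends to $0$, and $\mathcal G$ has a finite limit $\mathcal G_\infty$. Moreover
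\begin{equation}\label{dissipation}
\int_{\tau_*}^\infty\!\!\int\zeta^2\rho|U|^2<\infty .
\end{equation}
\end{lemma}

\begin{proof}
The function $f\mapsto\ln^2(e+f)$ is concave on $[0,\infty)$. Jensen's inequality with $f=\rho^{p-1}$ and \eqref{P2} therefore give $\int_{B_{5A}}\rho(1+\ln^2\rho)\lesssim\tau^2$. So the first term of $\mathcal G$ tends to $0$, and $\mathcal G$ is bounded by \eqref{energybound}. By \eqref{ssKS},
\[
\frac{d\mathcal G}{d\tau}=-\int\zeta^2\rho|U|^2-\alpha\eps\int\zeta^2\rho\ln\rho+\int\rho\,U\cdot\mathcal E,
\]
where
\[
\mathcal E(y)=\Big(\eps(1+\ln\rho)-\frac{|y|^2}{2n}\Big)\nabla\zeta^2-\int\nabla_yW\,\Gamma(y-z)\rho(z)\,dz+\int(\zeta(y)^2-W)\nabla\Gamma(y-z)\rho(z)\,dz .
\]
The choice of $W$ ensures that
\[
|\nabla_yW|\leq2\zeta(y)|\nabla\zeta(y)|,\qquad0\leq\zeta(y)^2-W\leq2\zeta(y)\big(\zeta(y)-\zeta(z)\big)_+ .
\]
For $y\in\mathcal A$, the last integral in $\mathcal E$ is $O(\zeta v)$ because $\zeta$ is Lipschitz. For $|y|<3A$ it only involves $|z|\geq4A$, and it is $O(\mathcal T)$. Hence
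\[
|\mathcal E|\lesssim\zeta\,\big[\mathbf 1_{\mathcal A}(1+v+\eps|\ln\rho|)+\mathcal T\big].
\]
As $\mathcal T$ is bounded, Young's inequality gives
\[
\frac{d\mathcal G}{d\tau}+\frac12\int\zeta^2\rho|U|^2\lesssim\int_{\mathcal A}\rho(1+v^2)+\mathcal T+\tau^2\eps .
\]
The right-hand side is integrable by \eqref{integrable}, and the lemma follows.
\end{proof}

\subsection{Identification of the limit points}

\begin{proposition}\label{pr:limits}
Assume that $\tau_k\to\infty$ and $\rho(\tau_k)\to\mu$ vaguely. Then $\mu$ is a central configuration of mass $m$, supported in $\overline{B_{2A}}$, and $E[\mu]=-\frac4n\mathcal G_\infty$. Moreover, with $Z_s$ now associated with $\mu$,
\begin{equation}\label{decaymu}
\int Z_s^2\,d\mu\lesssim s^{2\gamma}\qquad\text{for }0<s\leq1 .
\end{equation}
\end{proposition}

\begin{proof}
The mass and the support are given by Proposition \ref{pr:ejection}. For $\varphi\in C_c^\infty(B_{4A})$ we have $|\frac d{d\tau}\int\rho\varphi|\lesssim(\int\zeta^2\rho|U|^2)^{1/2}$. So \eqref{dissipation} implies $\rho(\tau_k+\tau)\to\mu$ for every $\tau\in[0,1]$. By lower semicontinuity, \eqref{energybound} gives $E[\mu]<\infty$, and \eqref{small} with $g=0$ and $r=1$ gives \eqref{decaymu}.

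Let $H(y,z)$ be continuous off the diagonal, with $|H|\lesssim\Gamma(y-z)$, and with $H=0$ when both $|y|,|z|\geq5A$. We claim that
\begin{equation}\label{bilinear}
\int_{\tau_k}^{\tau_k+1}\!\!\iint H\,\rho(y)\rho(z)\longrightarrow\iint H\,d\mu d\mu .
\end{equation}
Indeed, the region $|y-z|<s/2$ contributes $O(s^\gamma)+o(1)$ by \eqref{elementary} and \eqref{nodefect}. The region $|y-z|>L$ contributes $O(\Gamma(L))$. After cutting off these two regions, the kernel is continuous and compactly supported.

For $X\in C_c^\infty(B_{4A},\R^n)$, \eqref{dissipation} gives $\int_{\tau_k}^{\tau_k+1}\int\rho\,U\cdot X\to0$. The viscous part of this integral is $\iint\eps\rho\,\nabla\cdot X\to0$. By \eqref{sym} and \eqref{bilinear} we obtain \eqref{cc}. It then holds for all smooth $X$, since $\operatorname{supp}\mu\subset B_{4A}$.

Choosing $X=y$ in \eqref{cc}, we see that every central configuration satisfies
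\begin{equation}\label{virialcc}
I[\mu]=\frac{n(n-2)}2E[\mu],\qquad\text{that is,}\qquad\frac12E[\mu]+\frac1{2n}I[\mu]=\frac n4E[\mu].
\end{equation}
Finally, \eqref{bilinear} with $H=W\Gamma$ gives $\mathcal G_\infty=\lim\int_{\tau_k}^{\tau_k+1}\mathcal G=-\frac n4E[\mu]$.
\end{proof}

\subsection{Energy identity and proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
\textbf{Step 1.} \emph{Scale and profile.} We apply the above with $x_0=x_i$, and set $A_i=2A$ and $E_i=-\frac4n\mathcal G_\infty$. The first part of (i) is Proposition \ref{pr:ejection}. The second part follows from $\Gamma(2a)\rho(B_a(y))^2\leq E[\rho]\lesssim1$. The set $\mathcal K_i$ is the limit set of a continuous curve in a compact metric space, so it is compact and connected. Thus (ii) follows from Proposition \ref{pr:limits}.

\smallskip
\noindent\textbf{Step 2.} \emph{Energy identity.} We prove that $E[\rho(\tau)]\to\sum_iE_i$. This quantity does not depend on the center $x_0$. Let $\rho_i$ be the restriction of $\rho$ to the set $\{|x-x_i|<2A_iR(t)\}$. Any finitely many of these sets are eventually disjoint, and their mutual distances in the variable $y$ tend to infinity. By lower semicontinuity, $\liminf E[\rho]\geq\sum_iE_i$. In particular the sum is finite.

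For the converse, fix $\eta>0$ and let $\tilde\rho=\rho-\sum_{m_i>\eta}\rho_i$. For every $L$,
\begin{equation}\label{rest}
\limsup_{\tau\to\infty}\ \sup_y\tilde\rho(B_L(y))\leq\eta .
\end{equation}
Indeed, otherwise tightness and Lemma \ref{lem:trace} would show that, in the variable $x$, a sequence of offending balls shrinks to an atom $x_i$ with $m_i>\eta$. But $\int\rho_i\to m_i$, so the limit of $\tilde\rho$ in the variable $x$ has no atom at $x_i$.

Write $\Gamma=(\Gamma-\Gamma(s))_++\Gamma_s$, where $\Gamma_s=\min(\Gamma,\Gamma(s))$ is bounded and continuous. By (ii), $\limsup\iint\Gamma_s\rho_i\rho_i\leq E_i$. The interactions between different $\rho_i$ tend to $0$. With \eqref{nodefect} and \eqref{rest}, we get for $0<\ell\leq1$,
\[
\limsup_{\tau\to\infty}\frac1\ell\int_\tau^{\tau+\ell}E[\rho]\leq\sum_iE_i+\frac{Cs^\gamma}\ell+2M\big(\eta\Gamma(s)+M\Gamma(L)\big).
\]
We let $\eta\to0$ and $L\to\infty$, and then $s\to0$. By \eqref{energybound}, $\limsup E[\rho(\tau)]\leq e^{\alpha\ell}\sum_iE_i$. It remains to let $\ell\to0$.

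\smallskip
\noindent\textbf{Step 3.} \emph{Resolution.} Fix a metric for the vague topology. Let $\mu_i(t)$ be a point of $\mathcal K_i$ closest to the solution renormalized around $x_i$. Every sequence $t_k\to T$ has a subsequence along which, for each $i\leq J$, both converge vaguely to the same $\mu_i\in\mathcal K_i$.

Consider the Hilbert space $\dot H^{-1}$ with squared norm $E$. In it, the renormalized solution converges weakly to $\mu_i$, as it is bounded. The measures $\mu_i(t_k)$ converge strongly, as their norm equals that of $\mu_i$. The interactions between profiles with different centers tend to $0$. Expanding the square, we find
\[
R(t_k)^{n-2}E[\tilde u_J(t_k)]\longrightarrow\sum_iE_i-2\sum_{i\leq J}E_i+\sum_{i\leq J}E_i=\sum_{i>J}E_i .
\]
This is \eqref{resolution}.
\end{proof}

\section{Structure of the profiles}\label{sec:profiles}

Let $\mu\in\mathcal K_i$. Replacing $\mu$ by $m_i^{-1}\mu_{m_i^{-1/n},0}$ preserves \eqref{cc} and divides the energy by $m_i^{1+2/n}$. So we may assume that $\mu$ has mass $1$. We use the quantities \eqref{hae} with $\rho=\mu$ and $\chi\equiv1$, which is allowed by \eqref{decaymu}. We set
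\[
Y=h^2+s^2,\qquad\mathcal N=\frac{Y'}{2Y}=\frac{e+s^2}Y .
\]

\begin{proposition}[Frequency gap]\label{pr:gap}
The function $\mathcal N(s)+C_ns$ is nondecreasing, and $\mathcal N(s)\to1$ as $s\to0$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{Monotonicity.} We write \eqref{cc} by means of the last expression in \eqref{sym}, and let $X$ approximate $(y-x)\mathbf 1_{B_s(x)}$ through radial cut-offs. For almost every $s$,
\[
\frac s2\int_{\partial B_s(x)}|\nabla v|^2-s\int_{\partial B_s(x)}(\partial_\nu v)^2-\frac{n-2}2\int_{B_s(x)}|\nabla v|^2=-\frac1n\int_{B_s(x)}y\cdot(y-x)\,d\mu(y).
\]
We integrate against $d\mu(x)$, symmetrize the right-hand side, and use \eqref{st1}:
\[
e'=2a^2-\frac1{n\sigma s^{n-2}}\iint_{|x-y|<s}|x-y|^2\,d\mu d\mu\geq2a^2-C_ns^2h .
\]
Since $a^2+s^2-\mathcal N^2Y=\|w_s'-\mathcal Nw_s\|^2+(1-\mathcal N)^2s^2$, it follows that
\begin{equation}\label{almgren}
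\mathcal N'\geq\frac2Y\|w_s'-\mathcal Nw_s\|^2-C_ns .
\end{equation}
This proves the monotonicity. Hence $\mathcal N$ has a limit $\beta\geq0$ at $0$, and $\ln Y/\ln s\to2\beta$. As $Y\geq s^2$, we have $\beta\leq1$.

By \eqref{decaymu} and \eqref{st1}, $\|\theta_s\|\lesssim s^\gamma$ for all $s>0$. Since $sG_s\lesssim\sum_{j\geq0}2^{-j}\theta_{2^js}$, also $\|sG_s\|\lesssim s^\gamma$. Then \eqref{st3} and \eqref{st1} give $Y\lesssim s^{2\gamma}$ for $s\leq1$. So $\beta\geq\gamma$.

\smallskip
\noindent\textbf{Step 2.} \emph{Choice of centers.} Assume for contradiction that $0<\beta<1$. Then $h(s)^2\approx Y(s)\approx Y(4s)$ as $s\to0$. Set
\[
d_s(x)=s^{-n}\int_{B_{4s}(x)}\big|(y-x)\cdot\nabla v(y)+\beta(v(x)-v(y))\big|^2dy .
\]
The function $Y$ is nondecreasing. By \eqref{almgren}, $Y^{-1}\|w_s'-\mathcal Nw_s\|^2$ is integrable near $0$ against $ds/s$. Therefore
\[
\int d_s\,d\mu\lesssim\int_0^{4s}\Big(\frac\varsigma s\Big)^n\|w_\varsigma'-\beta w_\varsigma\|^2\,\frac{d\varsigma}\varsigma=o(h(s)^2).
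\]
Let $\bar d_s(x)$ be the average of $d_s$ on $B_s(x)$ with respect to $\mu$. Covering a ball by cubes of diameter $s/2$ shows that $\int_{B_s(z)}\mu(B_s(x))^{-1}d\mu(x)\lesssim1$. So $\int\bar d_s\,d\mu\lesssim\int d_s\,d\mu$. We also have $e(2s)\lesssim h(s)^2$. Hence there are a constant $C$ and numbers $\eta_s\to0$ such that the inequality
\[
\frac{d_s(x)+\bar d_s(x)}{\eta_s}+\frac{s^{2-n}}C\int_{B_{2s}(x)}|\nabla v|^2<\int w_s(x,\omega)^2\,d\omega
\]
holds after integration against $\mu$. It therefore holds at some point $x_s\in\operatorname{supp}\mu$ where both sides are finite. We denote its right-hand side at $x_s$ by $H_s>0$.

\smallskip
\noindent\textbf{Step 3.} \emph{Blow-up.} The functions $F_s(z)=H_s^{-1/2}(v(x_s)-v(x_s+sz))$ are subharmonic and bounded in $H^1(B_2)$. Along a sequence $s\to0$ they converge weakly to some $F$, and the measures $\pi_s=\Delta F_s$ converge vaguely on $B_2$ to $\pi=\Delta F\geq0$. By compactness of the trace, $\int_{\mathbb S^{n-1}}F^2d\omega=1$.

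The bound on $d_s(x_s)$ gives $z\cdot\nabla F_s-\beta F_s\to0$ in $L^2(B_2)$. So $F$ is homogeneous of degree $\beta$, and we extend it as such to $\R^n$. As $\beta$ is not an integer, $F$ is not harmonic. Thus $\pi\neq0$, its support is a cone, and
\begin{equation}\label{homog}
\pi(B_r)=r^{n-2+\beta}\pi(B_1)\qquad\text{for all }r>0 .
\end{equation}
The measure $\pi_s$ is a multiple of a rescaling of $\mu$, and $\pi_s(B_1)$ is bounded. The bound on $\bar d_s(x_s)$ therefore gives
\[
\int_{B_1}\min_{c\in\R}\big\|(z-\tilde z)\cdot\nabla F_s-\beta F_s-c\big\|_{L^2(B_2,dz)}^2\,d\pi_s(\tilde z)\longrightarrow0 .
\]
We subtract $z\cdot\nabla F_s-\beta F_s$ and pass to the limit by weak lower semicontinuity. This shows that $\tilde z\cdot\nabla F$ is constant on $B_2$ for $\pi$-almost every $\tilde z\in B_1$. Being homogeneous of degree $\beta-1\neq0$, it vanishes.

So $F$, and hence $\pi$, is invariant under translations by the linear span $\Lambda$ of $\operatorname{supp}\pi$. Then $\pi$ is a multiple of the Lebesgue measure on $\Lambda$. By \eqref{homog}, $\dim\Lambda=n-2+\beta$, which is not an integer. This contradiction proves that $\beta=1$.
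\end{proof}

\begin{proof}[Proof of Theorem \ref{th:profiles}]
(1) By Proposition \ref{pr:gap} and \eqref{st1}, $\int\mu(B_s(x))\,d\mu(x)\lesssim s^{n-2}h(s)\leq s^{n-1-o(1)}$ as $s\to0$. Summing over dyadic $s$ shows that the energies of order $\kappa<n-1$ are finite. A measure with finite $\kappa$-energy vanishes on Borel sets of dimension less than $\kappa$ \cite[Chapter 8]{Ma}.

\smallskip
(2) The identity is \eqref{virialcc}. By Proposition \ref{pr:gap}, $\mathcal N(s)\geq1/2$ at some radius $s$ that depends only on $n$. At this radius, \eqref{st3} and the bound $G_s\leq s^{1-n}$ give $h^2\leq2(e+s^2)\leq C_n(h+1)$. Hence $E[\mu]\leq h(s)+\Gamma(s)\leq C_n$.

For the lower bound, let $B$ be the centered ball of volume $1$. The function $\Phi_{\mathbf 1_B}+|y|^2/2n$ is constant on $B$ and larger outside. In particular $\mathbf 1_B$ is a central configuration. Applying \eqref{virialcc} to $\mu$ and to $\mathbf 1_B$, we get
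\begin{equation}\label{ball}
\frac n4\big(E[\mu]-E[\mathbf 1_B]\big)=\int\Big(\Phi_{\mathbf 1_B}+\frac{|y|^2}{2n}\Big)d(\mu-\mathbf 1_B)+\frac12E[\mu-\mathbf 1_B]\geq\frac12E[\mu-\mathbf 1_B].
\end{equation}
So we may take $c_n=E[\mathbf 1_B]$.

\smallskip
(3) Suppose that $\|\rho\|_{L^\infty}=(T-t)\|u\|_{L^\infty}$ stays bounded along a sequence of times. Then some $\mu\in\mathcal K_i$ has a bounded density. Its potential $v$ belongs to $C^1\cap W^{2,2}_{\rm loc}$, and \eqref{cc} means that $\nabla v=-y/n$ almost everywhere on $\Omega=\{\mu>0\}$. The gradient of a Sobolev function vanishes almost everywhere on its zero set. So $\Delta v=-1$ almost everywhere on $\Omega$, that is, $\mu=\mathbf 1_\Omega$ with $|\Omega|=1$.

Riesz's rearrangement inequality \cite[Theorem 3.7]{LL} gives $E[\mu]\leq E[\mathbf 1_B]$. All elements of $\mathcal K_i$ have the same energy, so by \eqref{ball} they all equal the uniform ball.
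\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} F.~J. Almgren, \emph{Dirichlet's problem for multiple valued functions and the regularity of mass minimizing integral currents}, in Minimal submanifolds and geodesics, North-Holland, 1979.

\bibitem{BLL} A.~L. Bertozzi, T.~Laurent and F.~L\'eger, \emph{Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions}, Math. Models Methods Appl. Sci. 22 (2012).

\bibitem{Bi} P.~Biler, \emph{Singularities of solutions to chemotaxis systems}, De Gruyter, 2020.

\bibitem{BT} J.~Binney and S.~Tremaine, \emph{Galactic dynamics}, 2nd ed., Princeton University Press, 2008.

\bibitem{BCKSV} M.~P. Brenner, P.~Constantin, L.~P. Kadanoff, A.~Schenkel and S.~C. Venkataramani, \emph{Diffusion, attraction and collapse}, Nonlinearity 12 (1999).

\bibitem{BC} F.~Buseghin and C.~Collot, \emph{Determination of the long-time dynamics for the 2D Keller--Segel equation at critical mass}, arXiv:2606.20866.

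\bibitem{BC2} F.~Buseghin and C.~Collot, \emph{Classification of the dynamics of radial solutions to the 2D parabolic-elliptic Keller--Segel system}, arXiv:2606.20870.

\bibitem{BDdPM} F.~Buseghin, J.~D\'avila, M.~del Pino and M.~Musso, \emph{Finite-time blow-up for the three dimensional axially symmetric Keller--Segel system}, arXiv:2508.08103.

\bibitem{CL} L.~A. Caffarelli and F.-H. Lin, \emph{Singularly perturbed elliptic systems and multi-valued harmonic functions with free boundaries}, J. Amer. Math. Soc. 21 (2008).

\bibitem{CNNZ} T.~T. Cao, V.~T. Nguyen, N.~Nouaili and H.~Zaag, \emph{Nonradial blowup for the 3D Keller--Segel system}, arXiv:2612.48098.

\bibitem{CGMN} C.~Collot, T.-E. Ghoul, N.~Masmoudi and V.~T. Nguyen, \emph{Collapsing-ring blowup solutions for the Keller--Segel system in three dimensions and higher}, J. Funct. Anal. 285 (2023).

\bibitem{DG} E.~De Giorgi, \emph{Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari}, Mem. Accad. Sci. Torino 3 (1957).

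\bibitem{Fl} G.~Fl\"uchter, \emph{Formation and behavior of Dirac singularities in the parabolic-elliptic Keller--Segel system in dimensions $n\geq3$}, arXiv:2605.00110.

\bibitem{GL} N.~Garofalo and F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. 35 (1986).

\bibitem{GK} Y.~Giga and R.~V. Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{GMS} Y.~Giga, N.~Mizoguchi and T.~Senba, \emph{Asymptotic behavior of type I blowup solutions to a parabolic-elliptic system of drift-diffusion type}, Arch. Ration. Mech. Anal. 201 (2011).

\bibitem{GS} I.~Glogi\'c and B.~Sch\"orkhuber, \emph{Stable singularity formation for the Keller--Segel system in three dimensions}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{HMV1} M.~A. Herrero, E.~Medina and J.~J.~L. Vel\'azquez, \emph{Finite-time aggregation into a single point in a reaction-diffusion system}, Nonlinearity 10 (1997).

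\bibitem{HMV2} M.~A. Herrero, E.~Medina and J.~J.~L. Vel\'azquez, \emph{Self-similar blow-up for a reaction-diffusion system}, J. Comput. Appl. Math. 97 (1998).

\bibitem{HNS} T.~Y. Hou, V.~T. Nguyen and P.~Song, \emph{Axisymmetric type II blowup solutions to the three-dimensional Keller--Segel system}, arXiv:2502.19775.

\bibitem{HQSW} T.~Y. Hou, X.~Qin, P.~Song and Z.~Wang, \emph{On the stability of type II blowup for the Keller--Segel system in high dimensions}, arXiv:2609.16467.

\bibitem{LL} E.~H. Lieb and M.~Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, 2001.

\bibitem{Ma} P.~Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{M} N.~Mizoguchi, \emph{Refined asymptotic behavior of blowup solutions to a simplified chemotaxis system}, Comm. Pure Appl. Math. 75 (2022).

\bibitem{Po} F.~Poupaud, \emph{Diagonal defect measures, adhesion dynamics and Euler equation}, Methods Appl. Anal. 9 (2002).

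\bibitem{Ro} R.~Rodiac, \emph{Description of limiting vorticities for the magnetic 2D Ginzburg--Landau equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019).

\bibitem{SaSe} E.~Sandier and S.~Serfaty, \emph{Vortices in the magnetic Ginzburg--Landau model}, Birkh\"auser, 2007.

\bibitem{SS} T.~Senba and T.~Suzuki, \emph{Chemotactic collapse in a parabolic-elliptic system of mathematical biology}, Adv. Differential Equations 6 (2001).

\bibitem{SW} P.~Souplet and M.~Winkler, \emph{Blow-up profiles for the parabolic-elliptic Keller--Segel system in dimensions $n\geq3$}, Comm. Math. Phys. 367 (2019).

\bibitem{Wi} A.~Wintner, \emph{The analytical foundations of celestial mechanics}, Princeton University Press, 1941.

\end{thebibliography}

\end{document}
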